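\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ht}{Ht}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rems}[equation]{Remarks}

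\title[Arithmeticity without a lattice]{Non-horospherical points and \\ arithmeticity without a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Hattori and of Avramidi and Morris, the points at infinity that fail to be horospherical limit points of an arithmetic lattice make up its rational Tits building. We prove a converse in which no group is given. Let $Y$ be a closed subset of an irreducible symmetric space~$X$ of noncompact type. Assume that nearest points in~$Y$ are unique, that $Y$ has bounded width, and that its non-horospherical points lie in countably many Weyl chambers. Then either $Y$ is the complement of a family of disjoint horoballs, or $Y$ is arithmetic: its non-horospherical points are the Tits building of a form of the isometry group over a number field, and $Y$ is at finite Hausdorff distance from an orbit of the corresponding arithmetic (approximate) lattice. Every isotropic form arises in this way.
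\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{defn}[{cf.\ \cite{Hattori,AM}}]
Let $X$ be an irreducible symmetric space of noncompact type, and let $Y \subseteq X$ be nonempty. We write $\Delta(Y)$ for the set of points of the visual boundary~$\partial X$ that are \emph{non-horospherical} for~$Y$, meaning that some horoball based there misses~$Y$. (Our horoballs are open.) This set is unchanged when $Y$ is replaced by a set at finite Hausdorff distance.
\end{defn}

If $Y$ is an orbit of an arithmetic lattice, then $\Delta(Y)$ is the rational Tits building. One inclusion is due to T.\,Hattori \cite{Hattori}. The other, which W.\,H.\,Rehn \cite{Rehn} had conjectured in special cases, was deduced by G.\,Avramidi and D.\,W.\,Morris \cite{AM} from a theorem of S.\,G.\,Dani \cite{Dani} on unipotent orbits. So the rational structure can be recovered from the way the thick part sits in~$X$. We show that it is in fact \emph{forced} by three geometric properties of the thick part, none of which mentions a group.

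\begin{defn} \label{ThickDefn}
A nonempty, closed, proper subset $Y$ of~$X$ is an \emph{abstract thick part} if it has the following properties.
\begin{enumerate}
\item[(T1)] Each point of~$X$ has a unique nearest point in~$Y$.
\item[(T2)] $\Delta(Y)$ is contained in a countable union of closed Weyl chambers.
\item[(T3)] $Y$ has \emph{bounded width}: there is $R>0$ such that, whenever a horoball~$B$ misses~$Y$ and $y \in Y \cap \partial B$, some horoball that misses $Y \cup B$ comes within distance~$R$ of~$y$.
\end{enumerate}
The \emph{rank} of~$Y$ is one more than the largest dimension of the intersection of $\Delta(Y)$ with a Weyl chamber.
\end{defn}

\begin{defn} \label{FormDefn}
Let $G$ be the identity component of the isometry group of~$X$, with Lie algebra~$\fg$. Put $k = \mathbb{C}$ if $\fg$ has a complex structure, and $k = \R$ otherwise.
\begin{enumerate}
\item A \emph{number field form} of~$\fg$ consists of a number field~$K$ that is a dense subfield of~$k$, and a Lie $K$-subalgebra $\fg_K$ with $\fg_K \otimes_K k = \fg$. We write $\GG$ for the adjoint $K$-group of~$\fg_K$.
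\item The \emph{rational Tits building} $\Delta_K \subseteq \partial X$ is the union of the boundaries of the flats that correspond to $K$-split tori of~$\GG$.
\item Let $\Lambda_K$ be the set of elements of $\GG(\mathcal{O}_K)$ whose images at the other archimedean places of~$K$ lie in a fixed, sufficiently large compact set.
\end{enumerate}
If $\GG$ is compact at the other archimedean places, then $\Lambda_K$ is an arithmetic lattice. In general, it is an arithmetic \emph{approximate} lattice \cite{BH}.
\end{defn}

\begin{thm} \label{MainThm}
Let $Y$ be an abstract thick part of~$X$, of rank~$q$.
\begin{enumerate}
\item \label{MainThm-one} If $q = 1$, then $X \smallsetminus Y$ is a disjoint union of horoballs.
\item \label{MainThm-two} If $q \ge 2$, then $\fg$ has a number field form of $K$-rank~$q$, such that $\Delta(Y) = \Delta_K$, and $Y$ is at finite Hausdorff distance from the orbits of~$\Lambda_K$.
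\end{enumerate}
\end{thm}

The conclusion cannot be sharpened, because all of these forms occur:

\begin{thm} \label{ExistThm}
For every number field form of~$\fg$ with positive $K$-rank, there is an abstract thick part $Y_K$ at finite Hausdorff distance from the orbits of~$\Lambda_K$, and $\Delta(Y_K) = \Delta_K$.
\end{thm}

Together, the two theorems give a classification.

\begin{cor} \label{Classify}
The abstract thick parts of rank at least two, taken up to finite Hausdorff distance, are in bijection with the number field forms of~$\fg$ of rank at least two. In particular:
\begin{itemize}
\item such a set~$Y$ is determined by $\Delta(Y)$, up to finite Hausdorff distance, and
\item up to isometry and finite Hausdorff distance, there are only countably many of them.
\end{itemize}
\end{cor}

\begin{rems} \
\begin{enumerate} \itemsep=\smallskipamount
\item The arithmeticity theorem of G.\,A.\,Margulis \cite{Margulis} starts from a discrete group. Its extensions by S.\,Machado \cite{Machado} and E.\,Hrushovski \cite{Hrushovski} start from a discrete approximate group. In Theorem~\ref{MainThm}, no symmetry of~$Y$ is assumed, even an approximate one, and the main task is to construct some. We do not use those theorems. A combinatorial relative of our result is the rigidity of $2$-spherical twin buildings \cite{MR}.

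\item For a lattice, the last assertion of Theorem~\ref{ExistThm} is the theorem of Hattori and Avramidi--Morris (for irreducible~$X$). So we obtain a proof of that theorem without unipotent dynamics, and extend it to approximate lattices. The set~$Y_K$ itself is familiar. It is a semistable locus in the style of U.\,Stuhler \cite{Stuhler} and D.\,Grayson \cite{Grayson}, and is close to the truncations in \cite{Leuzinger,Saper}.

\item Neither (T2) nor (T3) can be dropped. A closed ball satisfies (T1) and~(T3). The complement of a horoball satisfies (T1) and~(T2), and so does the complement of several horoballs that are based in one chamber.

\item The thick part of a nonarithmetic cusped hyperbolic manifold shows that $Y$ need not be arithmetic when $q = 1$. We do not know whether this can happen when $X$ has higher rank. We also do not treat reducible~$X$.
\end{enumerate}
\end{rems}

Section~\ref{PrelimSect} collects background. In Sections~\ref{ConvexSect} and~\ref{AptSect}, we show that $\Delta(Y)$ is convex and is a union of round spheres. This is enough to prove Theorem~\ref{ExistThm}, in Section~\ref{ExistSect}. The heart of the paper is Section~\ref{RigidSect}, which produces many unipotent isometries that move~$Y$ only a bounded distance. It is a metric version of the chamber-by-chamber rigidity arguments of J.\,Tits \cite[Ch.~4]{Tits}. The errors stay bounded because a spherical building has finite diameter. The number field is extracted from these isometries in Section~\ref{ArithSect}.

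\section{Preliminaries} \label{PrelimSect}

\begin{notation}
The group $G$ acts on~$X$ on the left, and is identified with its image in $\GL(\fg)$. The metric is scaled so that it is given on maximal flats by $\langle A,B \rangle = \tr_k(\ad A \ad B)$. Subsets of a unipotent group~$N$ are called \emph{relatively dense} if their product with some compact set (on the right) is all of~$N$.
\end{notation}

\subsection{The Tits cone}

General references are \cite[Ch.~II.8--II.10]{BridsonHaefliger} and \cite{CornutBook}.

Let $\cone$ be the set of asymptote classes of geodesic rays of any constant speed, including~$0$. As the Euclidean cone over the Tits boundary, it is a CAT(0) space, and $\partial X$ is its unit sphere. For $\xi \in \cone$, let $\xi_x \in T_xX$ be the initial velocity of the ray from~$x$ in the class~$\xi$. Then $|\xi_x - \eta_x| \le d(\xi,\eta)$, with equality if $x$ lies on a flat that contains rays in both classes.

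An element of~$\fg$ that is diagonalizable with real eigenvalues determines a point of~$\cone$. If $F = (\exp \fa) o$ is a maximal flat, this identifies $\fa$ with a Euclidean subspace of~$\cone$. Any two points $\xi,\eta$ lie in such a subspace, and $\xi + \eta$ and $\langle \xi,\eta \rangle$ do not depend on which one is used to compute them. We call $\eta$ an \emph{antipode} of~$\xi$ if $\xi + \eta = 0$. The CAT(0) inequality says that
\begin{equation} \label{Concave}
\langle \xi + \eta, \zeta \rangle \ge \langle \xi,\zeta \rangle + \langle \eta,\zeta \rangle .
\end{equation}
A \emph{Busemann function for~$\xi$} is a function on~$X$ whose gradient at each~$x$ is~$-\xi_x$. Let $P_\xi$ be the stabilizer of~$\xi$, and $N_\xi$ its unipotent radical. We use the following facts freely.
\begin{itemize}
\item $N_\xi$ acts simply transitively on the antipodes of~$\xi$.
\item Every point of~$\cone$ close enough to~$\xi$ shares a closed chamber with~$\xi$, and all points that do so are fixed by~$N_\xi$.
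\item A unipotent element that fixes~$\xi$ preserves the Busemann functions for~$\xi$.
\item Disjoint horoballs have antipodal base points.
\end{itemize}

\begin{lem} \label{Busemann}
Let
\begin{itemize}
\item $F = (\exp\fa) o$ be a maximal flat, and $0 \ne \eta \in \fa$,
\item $b_\xi$ be the Busemann function for $\xi \in \fa$ that vanishes at~$o$, and
\item $Z$ be the union of the geodesics from $-\eta$ to~$\eta$, so that $N_\eta \times Z \to X$ is a diffeomorphism.
\end{itemize}
Then:
\begin{enumerate}
\item \label{Busemann-sub} $b_{\xi+\zeta} \le b_\xi + b_\zeta$ for $\xi,\zeta \in \fa$, with equality on~$F$.
\item \label{Busemann-lin} For each closed chamber $c$ of~$\fa$, there is a $1$-Lipschitz map $I_c \colon X \to \fa$ with $b_\xi(x) = -\langle \xi, I_c(x) \rangle$ for all $\xi \in c$.
\item \label{Busemann-min} For $\xi \in \fa$, the function $b_\xi$ has constant derivative $-\langle \xi,\eta \rangle$ along the geodesics in~$Z$ of velocity~$\eta$. Also, $b_\xi(nz) \ge b_\xi(z)$ for $n \in N_\eta$ and $z \in Z$.
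\item \label{Busemann-proper} The function $n \mapsto b_{-\eta}(no)$ is proper on~$N_\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{Busemann-sub}) The number $b_\xi(x)$ is the limit of $\bigl( d(x, \exp(t\xi) o)^2 - t^2|\xi|^2 \bigr)/2t$ as $t \to \infty$. This is convex in~$\xi$, because $X$ is CAT(0).

(\ref{Busemann-lin}) Let $I_c$ be the Iwasawa projection.

(\ref{Busemann-min}) The set $Z$ splits isometrically as a product with the line in the direction~$\eta$. This gives the first assertion, and shows that $b_{\eta + \epsilon\xi} = b_\eta + \epsilon b_\xi$ on~$Z$ for $\epsilon>0$. If $\epsilon$ is small, then $b_\eta$ and $b_{\eta+\epsilon\xi}$ are both $N_\eta$-invariant. So $\epsilon b_\xi(z) = b_{\eta+\epsilon\xi}(nz) - b_\eta(nz) \le \epsilon b_\xi(nz)$.

(\ref{Busemann-proper}) The convex function $b_\eta + b_{-\eta}$ attains its minimum exactly on~$Z$. It is invariant under $L = P_\eta \cap P_{-\eta}$, which is transitive on~$Z$. So each of its sublevel sets is within bounded distance of~$Z$. Hence, if $b_{-\eta}(no)$ is bounded, then $no = l n' l' o$, where $l \in L$, and where $n' \in N_\eta$ and $l' \in L$ are bounded. This forces $ll'o = o$ and $n = l n' l^{-1}$, so $l$ and~$n$ are bounded.
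\end{proof}

\begin{defn} \label{HeightDefn}
A \emph{height} is a family $(h_\xi)_{\xi \in \cone}$, where each $h_\xi$ is either a Busemann function for~$\xi$ or identically $+\infty$, such that
$$ h_0 = 0, \qquad h_{t\xi} = t h_\xi \ \ (t>0), \qquad h_{\xi+\eta} \le h_\xi + h_\eta . $$
In particular, $h_\xi + h_\eta \ge 0$ whenever $\xi$ and $\eta$ are antipodes.
\end{defn}

\subsection{Roots of a flat subspace} \label{RootSubsect}

Let $V \neq 0$ be a linear subspace of~$\fa$. Its \emph{roots} are its nonzero weights~$\alpha$ on~$\fg$, with weight spaces~$\fg_\alpha$. We view them as vectors in~$V$. Their kernels cut $V$ into closed cones, which we call \emph{cells}, and the codimension-one faces of cells are \emph{panels}.

All interior points of a cell~$\sigma$ have the same stabilizer~$P_\sigma$, and its unipotent radical~$N_\sigma$ fixes $\sigma$ pointwise. A closed chamber of~$\cone$ that contains an interior point of~$\sigma$ contains all of~$\sigma$.

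Put $U_\alpha = \exp \sum_{c>0} \fg_{c\alpha}$. A \emph{gallery} is a sequence of cells in which neighbors share a panel. There is a gallery $\sigma = \sigma_0, \ldots, \sigma_m = -\sigma$ that crosses each kernel once, and its first panel can be prescribed. Let $\ker \alpha_i$ be the $i$th kernel crossed, with $\alpha_i \ge 0$ on~$\sigma$. Multiplication is a diffeomorphism
\begin{equation} \label{Factor}
U_{\alpha_1} \times \cdots \times U_{\alpha_m} \to N_\sigma, \qquad (u_1,\ldots,u_m) \mapsto n = u_1 \cdots u_m ,
\end{equation}
and $n \mapsto u_1$ is a homomorphism. For $p \in \sigma$, we have $n \in N_p$ if and only if $u_i = 1$ whenever $\alpha_i(p) = 0$.

\begin{lem} \label{PosSpan}
If $0 \ne p \in V$, then $-p$ and the roots $\alpha$ with $\alpha(p) > 0$ generate~$V$ as a convex cone.
\end{lem}

\begin{proof}
The Lie algebras of $N_p$ and~$N_{-p}$ generate an ideal, which must be~$\fg$. So these roots span~$V$. By the formula for the Killing form, $p$ is a combination of all of them with strictly positive coefficients.
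\end{proof}

\section{The non-horospherical points form a convex set} \label{ConvexSect}

\begin{notation}
Let $Y$ be a nonempty, closed, proper subset of~$X$ that satisfies~(T1).
\begin{itemize}
\item $\pi \colon X \to Y$ is the nearest point projection. It is continuous.
\item $\D \subseteq \cone$ is the cone over $\Delta(Y)$.
\item For $\xi \in \D$, let $h_\xi$ be the Busemann function for~$\xi$ with $\inf_Y h_\xi = 0$. For $\xi \notin \D$, let $h_\xi = +\infty$.
\item $\mu(x) \in \cone$ is the class of the ray~$r$ with $r(0) = \pi(x)$ and $r(1) = x$. The nonzero values of~$\mu$ are the \emph{normals} of~$Y$.
\end{itemize}
\end{notation}

The first lemma is a classical argument from the theory of Chebyshev sets.

\begin{lem} \label{Sun}
For each $x \in X$, the point $\mu(x)$ is the unique minimizer of $Q_x(\xi) = h_\xi(x) + \frac12 |\xi|^2$. In particular, $\mu(x) \in \D$. Furthermore,
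\begin{equation} \label{Dist}
d(x,Y) = \max_{|\xi| \le 1} \bigl( -h_\xi(x) \bigr) .
\end{equation}
\end{lem}

\begin{proof}
We may assume $x \notin Y$. Since $\pi$ is continuous, $\delta = d(\,\cdot\,,Y)$ is $C^1$ on $X \smallsetminus Y$, with unit gradient. By Peano's theorem, there is a gradient curve that starts at~$x$ and is defined for all positive time. Append it to the segment from $\pi(x)$ to~$x$. The result is a unit speed path on which $\delta$ equals arc length, so it is a geodesic ray. The open balls centered on this ray with $\pi(x)$ on their boundary miss~$Y$, and their union is a horoball. Hence $\eta = \mu(x)/\delta(x)$ is in $\Delta(Y)$, and $h_\eta(x) = -\delta(x)$.

For every unit~$\xi$, we have $h_\xi(x) \ge h_\xi(\pi(x)) - \delta(x) \ge -\delta(x)$. Equality requires $h_\xi$ to decrease at unit rate from $\pi(x)$ to~$x$, which means $\xi = \eta$. Both assertions follow.
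\end{proof}

For the rest of this section, and in Section~\ref{AptSect}, we assume the following weak form of~(T2).
\begin{enumerate}
\item[(T2$'$)] The normals of~$Y$ lie in countably many closed chambers.
\end{enumerate}

\begin{lem} \label{Lipschitz}
The map $\mu \colon X \to \cone$ is $1$-Lipschitz.
\end{lem}

\begin{proof}
First suppose that $\eta = \mu(x)$ and $\eta' = \mu(x')$ are in one closed chamber~$c$. For $\xi \in c$, Lemma~\ref{Busemann}(\ref{Busemann-lin}) gives $h_\xi(x) = \sup_{y \in Y} \langle \xi, I_c(y) - I_c(x) \rangle$, which is convex in~$\xi$. Therefore $Q_x(\eta') \ge Q_x(\eta) + \frac12|\eta - \eta'|^2$. Adding the same inequality with $x$ and~$x'$ interchanged, we get
$$ |\eta - \eta'|^2 \le \langle \eta - \eta', I_c(x) - I_c(x') \rangle \le |\eta-\eta'| \, d(x,x') . $$

Now let $(x_t)_{0 \le t \le T}$ be any unit speed geodesic. Choose $z \in X$ on a flat that contains rays in the classes $\mu(x_0)$ and $\mu(x_T)$. The function $f(t) = |\mu(x_t)_z - \mu(x_0)_z|$ is continuous. By (T2$'$) and the first paragraph, $[0,T]$ is a countable disjoint union of Borel sets, on each of which $f$ is $1$-Lipschitz. So the interval $f([0,T])$ has measure at most~$T$. Hence $d\bigl(\mu(x_0),\mu(x_T)\bigr) = f(T) \le T$.
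\end{proof}

\begin{lem} \label{NInvt}
We have $\mu(nx) = \mu(x)$ for all $n \in N_{\mu(x)}$.
\end{lem}

\begin{proof}
Put $\eta = \mu(x)$. Since $\mu$ is continuous and $N_\eta$ is connected, it is enough to consider~$n$ near~$1$. Then $\eta' = \mu(nx)$ is near~$\eta$, by Lemma~\ref{Lipschitz}, so $n$ fixes both points. Thus $Q_x$ and $Q_{nx}$ agree at $\eta$ and at~$\eta'$. Uniqueness of the minimizer gives $\eta' = \eta$.
\end{proof}

\begin{prop} \label{IsHeight}
The family $(h_\xi)$ is a height. In particular, $\D + \D \subseteq \D$.
\end{prop}

\begin{proof}
We first show that
\begin{equation} \label{VarIneq}
h_\xi(x) \ge -\langle \xi, \mu(x) \rangle \qquad \text{for all $\xi \in \D$ and $x \in X$.}
\end{equation}
We may assume $\eta = \mu(x)$ is nonzero. Apply Lemma~\ref{Busemann} to some~$\fa$ that contains $\xi$ and~$\eta$, and write $x = nz$. By Lemma~\ref{NInvt}, we have $\mu(z) = \eta$. So $z$ is reached from $\pi(z)$ in unit time, along a geodesic in~$Z$ of velocity~$\eta$. By Lemma~\ref{Busemann}(\ref{Busemann-min}),
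$$ h_\xi(x) \ge h_\xi(z) = h_\xi(\pi(z)) - \langle \xi,\eta \rangle \ge -\langle \xi,\eta \rangle . $$

Now let $\xi,\xi' \in \D$, put $\zeta = \xi + \xi'$, and choose a maximal flat~$F$ that contains rays in the classes $\xi$ and~$\xi'$. Let $b$ be the Busemann function for~$\zeta$ that equals $h_\xi + h_{\xi'}$ on~$F$. By Lemma~\ref{Busemann}(\ref{Busemann-sub}), we have $b \le h_\xi + h_{\xi'}$ everywhere. For $x \in F$ and $y \in Y$, the inequalities \eqref{VarIneq} and~\eqref{Concave} give
$$ b(x) \ge -\langle \zeta,\mu(x) \rangle \ge -|\zeta| \, d(x,y) . $$
Let $x$ move to infinity along a ray of class~$\zeta$. Then $b(x) + |\zeta| \, d(x,y)$ tends to $b(y)$. (This is trivial if $\zeta = 0$.) So $b \ge 0$ on~$Y$. This means that $\zeta \in \D$ and $h_\zeta \le b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}(\ref{MainThm-one})]
If $q = 1$, then any two distinct points of $\Delta(Y)$ are antipodal, because otherwise $\Delta(Y)$ would contain the arc between them. So the horoballs $\{h_\xi < 0\}$, for $\xi \in \Delta(Y)$, are disjoint. Their union is $X \smallsetminus Y$, by~\eqref{Dist}.
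\end{proof}

\section{The non-horospherical set is a union of spheres} \label{AptSect}

We now assume (T3) as well. Each set $\D \cap \fa$ is a convex cone. Let $q \ge 1$ be the largest of their dimensions.

\begin{lem} \label{Generic}
Let
\begin{itemize}
\item $F = (\exp \fa) o$ be a maximal flat,
\item $V$ be a $q$-dimensional subspace of~$\fa$, and
\item $\eta$ be an interior point of a cell~$\sigma$ of~$V$, such that $\D$ contains a neighborhood of~$\eta$ in~$V$.
\end{itemize}
Then:
\begin{enumerate}
\item \label{Generic-in} $\D \subseteq N_\sigma V$.
\item \label{Generic-contact} There is $v \in V$ with $\langle \xi,v \rangle \le h_\xi(o)$ for all $\xi \in V$, such that the point $y = (\exp v) o$ satisfies $h_\eta(y) = 0$ and $N_\sigma y \subseteq Y$. In particular, $\eta$ is a normal.
\item \label{Generic-apt} $nV \subseteq \D$ for some $n \in N_\sigma$.
\end{enumerate}
\end{lem}

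\begin{proof}
(\ref{Generic-in}) Given $\xi \in \D$, choose a maximal flat subspace~$\fa'$ that contains $\xi$ and~$\eta$. It contains~$\sigma$. The antipode of~$\eta$ in~$\fa'$ is $n(-\eta)$ for some $n \in N_\sigma$, so $nV \subseteq \fa'$. The convex cone $\D \cap \fa'$ has dimension at most~$q$, and contains an open subset of~$nV$. Hence it is contained in~$nV$.

(\ref{Generic-contact}) Let $v$ be a subgradient at~$\eta$ of the sublinear function $\xi \mapsto h_\xi(o)$ on~$V$. Then $h_\eta(y) = 0$, and $h_\zeta(y) \ge 0$ for $\zeta \in \sigma$. The same holds at every $y' \in N_\sigma y$. If $\xi \in \D$, then (\ref{Generic-in}) shows that $\eta + \epsilon\xi \in \sigma$ for small $\epsilon>0$. So
$$ 0 \le h_{\eta+\epsilon\xi}(y') \le \epsilon h_\xi(y') . $$
By~\eqref{Dist}, we have $y' \in Y$. It follows that $\mu\bigl((\exp\eta) y\bigr) = \eta$.

(\ref{Generic-apt}) Applying (T3) at~$y$ gives an antipode $n(-\eta)$ in~$\D$. Together with a neighborhood of~$\eta$ in~$\sigma$, it generates $nV$ as a cone.
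\end{proof}

\begin{notation}
Fix a maximal flat $F = (\exp\fa) o$ and a $q$-dimensional subspace $V \subseteq \fa$ with $V \subseteq \D$. A \emph{cell of~$\D$} is a set $g\sigma$, where $\sigma$ is a cell of~$V$, and $g \in G$ satisfies $gV \subseteq \D$. For $g \in G$, put
$$ \|g\| = \sup \{\, h_{g\xi}(go) \mid \xi \in V, \ |\xi| \le 1 \,\} \in [0,\infty] . $$
This is finite if and only if $gV \subseteq \D$. (In the arithmetic case, it measures the denominator of a unipotent element.) For any other height~$h'$, define $\|g\|'$ in the same way.

\emph{Constants will depend only on $X$, $V$, $o$, the width~$R$, and the parameters that are named.} They will not otherwise depend on~$Y$. So we may reduce a statement about~$g$ to the case $g = 1$ by replacing $Y$ with $g^{-1}Y$.
\end{notation}

Subadditivity gives the following rule, which we use throughout.
\begin{equation} \label{SpanRule}
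\parbox{0.85\textwidth}{If a finite set $\Xi$ generates~$V$ as a cone, and $h'_{g\xi}(go) \le s$ for all $\xi \in \Xi$, where $s \ge 0$, then $\|g\|' \le C_\Xi \, s$.}
\end{equation}

\begin{cor} \label{Galleries}
Let $\sigma$ be a cell of~$V$, and let $\xi \in \D$. There is a gallery of cells of~$\D$ from~$\sigma$ to a cell that contains~$\xi$, whose length is at most the number of cells of~$V$. Every interior point of a cell of~$\D$ is a normal.
\end{cor}

\begin{proof}
Choose $n \in N_\sigma$ with $\xi \in nV$. Consider the cells of~$nV$ whose interior meets the interior of the $q$-dimensional convex cone $\D \cap nV$. They cover this cone, and any two are joined by a gallery of such cells. They are cells of~$\D$, by Lemma~\ref{Generic}(\ref{Generic-apt}). The last assertion is Lemma~\ref{Generic}(\ref{Generic-contact}).
\end{proof}

The next lemma uses the fact that $R$ is uniform.

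\begin{lem} \label{Frames} \
\begin{enumerate}
\item \label{Frames-exist} There is a constant $C_0$, such that every cell of~$\D$ has the form $g\sigma$ with $\|g\| \le C_0$.
\item \label{Frames-dense} Given $t$ and a cell~$\sigma$ of~$V$, there are a constant~$t'$ and a compact set $\omega \subseteq N_\sigma$, such that if $\|g\| \le t$, then
$$ N_\sigma = \{\, n \in N_\sigma : \|gn\| \le t' \,\} \cdot \omega . $$
\end{enumerate}
\end{lem}

\begin{proof}
Fix a unit vector $\eta_0$ in the interior of a cell~$\sigma$ of~$V$.

(\ref{Frames-exist}) We may assume the given cell is~$\sigma$. For each unit~$\eta$ in its interior, let $y_\eta \in F$ be the point provided by Lemma~\ref{Generic}(\ref{Generic-contact}). By (T3), there is $n_\eta \in N_\sigma$ with $h_{n_\eta(-\eta)}(y_\eta) \le R$. By Lemma~\ref{Busemann}(\ref{Busemann-min}), we also have $h_{n_\eta(-\eta)}(n_\eta y_\eta) \le R$. Hence the function
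$$ z \mapsto h_\eta(z) + h_{n_\eta(-\eta)}(n_\eta z) , $$
which is constant on~$F$, is at most~$R$. Its second term is nonnegative at $z = y_{\eta_0}$, because $N_\sigma y_{\eta_0} \subseteq Y$. So $h_\eta(y_{\eta_0}) \le R$ for every~$\eta$.

Write $y_{\eta_0} = (\exp v) o$, and put $g = n_{\eta_0} \exp v$. Then $g\sigma = \sigma$. We have $h_{g\xi}(go) \le R$ for $\xi = -\eta_0$, and for all unit $\xi$ in the interior of~$\sigma$. Now apply~\eqref{SpanRule}.

(\ref{Frames-dense}) Assume $g = 1$. The point $y = y_{\eta_0}$ is within distance~$t$ of~$o$, since $|v|^2 \le h_v(o) \le t|v|$. Given $n_0 \in N_\sigma$, apply (T3) at~$n_0y$ to get $n \in N_\sigma$ with $h_{n(-\eta_0)}(n_0y) \le R$. Since $ny \in Y$, Lemma~\ref{Busemann}(\ref{Busemann-min}) gives
$$ 0 \le h_{n(-\eta_0)}(ny) \le h_{n(-\eta_0)}(n_0y) \le R . $$
By Lemma~\ref{Busemann}(\ref{Busemann-proper}), $n^{-1}n_0$ lies in a compact set that depends only on~$t$. Also, $h_{n(-\eta_0)}(no) \le R + t$, and $h_{n\xi}(no) = h_\xi(o) \le t|\xi|$ for $\xi \in \sigma$. So \eqref{SpanRule} bounds~$\|n\|$.
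\end{proof}

\section{Every isotropic form has an abstract thick part} \label{ExistSect}

Fix a number field form of positive $K$-rank, and let $\D_K$ be the cone over~$\Delta_K$. If $\fs \subseteq \fg$ is the real span of the cocharacters of a maximal $K$-split torus, then $\D_K = \GG(K) \, \fs$, and any two points of~$\D_K$ lie in one translate of~$\fs$. The construction below follows \cite{Stuhler,Grayson}, and takes from C.\,Cornut \cite{CornutHN} the description of the Harder--Narasimhan filtration as the solution of a convex problem.

\begin{notation}
Let $v_0$ be the place given by $K \subset k$. We put a norm on $\fg_K \otimes K_v$ for each place~$v$.
\begin{itemize}
\item At the finite places, use a fixed $\mathcal{O}_K$-lattice in~$\fg_K$. Its stabilizer is $\Gamma = \GG(\mathcal{O}_K)$.
\item At the archimedean places $v \ne v_0$, fix any Euclidean or Hermitian norm.
\item At~$v_0$, use a constant multiple of the norm given by the Cartan involution at a variable point $x \in X$.
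\end{itemize}
For a $K$-subspace $W$ of~$\fg_K$ with basis $w_1,\ldots,w_m$, put
$$ \Ht_x(W) = \prod_v \| w_1 \wedge \cdots \wedge w_m \|_v^{[K_v : \Q_v]/[k:\R]} . $$
The constant at~$v_0$ is chosen to make $\Ht_x(\fg_K) = 1$. For $\xi \in \D_K$, let $\fg^{\xi \ge t}$ be the sum of the eigenspaces of $\ad\xi$ with eigenvalue at least~$t$. It is defined over~$K$, and depends only on the point $\xi \in \cone$. Put
$$ h^K_\xi(x) = \int_{\R} \log \Ht_x(\fg^{\xi \ge t}) \, dt, \qquad Y_K = \{\, x \in X \mid \text{$h^K_\xi(x) \ge 0$ for all $\xi \in \D_K$} \,\} , $$
and let $h^K_\xi = +\infty$ for $\xi \notin \D_K$. A subset of $\GG(K)$ is \emph{bounded off~$v_0$} if its matrix entries have a common denominator, and are bounded at each archimedean place $v \ne v_0$.
\end{notation}

We need two classical facts \cite[\S2.8]{BG}. For fixed~$x$, only finitely many subspaces have $\Ht_x$ below a given bound, and
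$$ \Ht_x(W + W') \, \Ht_x(W \cap W') \le \Ht_x(W) \, \Ht_x(W') . $$

\begin{lem} \label{KHeight} \
\begin{enumerate}
\item \label{KHeight-is} The family $(h^K_\xi)$ is a height.
\item \label{KHeight-invt} If $g$ ranges over a set that is bounded off~$v_0$, then $|h^K_{g\xi}(gx) - h^K_\xi(x)| \le C|\xi|$ for all $\xi \in \D_K$ and $x \in X$, with $C$ depending only on the set.
\item \label{KHeight-min} For each~$x$, the function $\xi \mapsto h^K_\xi(x)$ has a minimum on $\{|\xi| \le 1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{KHeight-is}) Write $X = N (\exp\fa') x_0$, using an Iwasawa decomposition whose closed positive chamber contains~$\xi$. The function $h^K_\xi$ is $N$-invariant. Translation by $\exp A$, for $A \in \fa'$, changes it by
$$ -\int_\R \tr_k\bigl( \ad A \mid \fg^{\xi \ge t} \bigr) \, dt = -\langle A,\xi \rangle . $$
So it is a Busemann function for~$\xi$. To prove subadditivity on a translate of~$\fs$, choose a $K$-basis of weight vectors. Then $\log \Ht_x$ is a submodular function of the subsets of this basis, and $h^K_\xi(x)$ is its Lov\'asz extension, evaluated at the vector of eigenvalues of $\ad \xi$. That extension is convex \cite{Lovasz}.

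(\ref{KHeight-invt}) The ratio $\Ht_{gx}(gW)/\Ht_x(W)$ is bounded above and below.

(\ref{KHeight-min}) Divide $\fs$ into finitely many simplicial cones, on each of which the weights of~$\fg$ (including~$0$) keep a fixed order. The function $\xi \mapsto h^K_\xi(x)$ is linear on each $\GG(K)$-translate of these cones. The unit generators~$\rho$ of such a cone lie in one chamber, so their inner products are nonnegative. Hence, deleting from~$\xi$ the generators with $h^K_\rho(x) \ge 0$ increases neither $|\xi|$ nor $h^K_\xi(x)$. Only finitely many generators have $h^K_\rho(x) < 0$, because this bounds $\Ht_x$ on every term of the filtration of~$\rho$. So we are minimizing over a compact set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ExistThm}]
\emph{Nearest points.} Let $x \notin Y_K$. Choose a unit $\eta \in \D_K$ that maximizes $\delta = -h^K_\eta(x) > 0$. Let $y$ be the point reached by moving from~$x$ a distance~$\delta$ directly away from~$\eta$, so that $h^K_\eta(y) = 0$. For $\xi \in \D_K$ and small $\epsilon>0$, the point $\zeta = \eta + \epsilon\xi$ shares a chamber with~$\eta$. Therefore
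$$ \epsilon h^K_\xi(y) \ge h^K_\zeta(y) = h^K_\zeta(x) + \delta\langle \zeta,\eta \rangle \ge \delta\bigl( \langle \zeta,\eta \rangle - |\zeta| \bigr) = O(\epsilon^2) . $$
So $y \in Y_K$. Every other point within distance~$\delta$ of~$x$ has $h^K_\eta < 0$. This proves (T1). It also shows that all normals lie in~$\D_K$, which gives (T2$'$), and that
\begin{equation} \label{DistK}
d(x,Y_K) = \max_{|\xi| \le 1} \bigl( -h^K_\xi(x) \bigr) .
\end{equation}

\emph{Comparison with~$\Lambda_K$.} Fix $x_0 \in X$. By Lemma~\ref{KHeight}(\ref{KHeight-invt}) and~\eqref{DistK}, the set $\Lambda_K x_0$ is within bounded distance of~$Y_K$. For the converse we use reduction theory \cite[\S\S13, 15]{Borel}, which says that
$$ \prod_{v \mid \infty} \GG(K_v) = \Gamma \cdot \Phi \cdot \exp(\fs^+) \cdot \Omega . $$
Here $\Phi \subset \GG(K)$ is finite, $\Omega$ is compact, and $\fs^+$ is a chamber of~$\fs$, embedded diagonally. Given $x = gx_0 \in Y_K$, write $(g,1,\ldots,1) = \gamma \varphi (\exp A) \omega$ accordingly. The calculation in Lemma~\ref{KHeight}(\ref{KHeight-is}), made at each archimedean place, gives
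$$ 0 \le h^K_{\gamma\varphi A}(x) = -\frac{[K:\Q]}{[k:\R]} \, |A|^2 + O(|A|) . $$
So $A$ is bounded. Hence $\gamma \in \Lambda_K$ (if the compact set in Definition~\ref{FormDefn} is large enough), and $d(x,\gamma x_0)$ is bounded.

\emph{Width.} Suppose a horoball~$B$ misses~$Y_K$, and $y \in Y_K \cap \partial B$. By the first paragraph, applied to a point on the ray from~$y$ to the base point of~$B$, we have $B = \{h^K_\xi < 0\}$ for some $\xi \in \Delta_K$. Choose $\gamma \in \Lambda_K$ with $\gamma x_0$ at bounded distance from~$y$. Being opposite is a Zariski open condition, so there is a finite set of chambers of~$\Delta_K$ that contains an opposite of every chamber of~$\Delta_K$. Thus $\gamma^{-1}\xi$ has an antipode $\zeta \in \Delta_K$ with $h^K_\zeta(x_0)$ uniformly bounded. The horoball $\{h^K_{\gamma\zeta} < 0\}$ misses $Y_K \cup B$, and is at bounded distance from~$y$. This proves (T3).

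\emph{Non-horospherical points.} It is clear that $\Delta_K \subseteq \Delta(Y_K)$. Since (T1), (T2$'$) and (T3) hold, Corollary~\ref{Galleries} applies to~$Y_K$. So each point of $\Delta(Y_K)$ is in a cell whose interior consists of normals. These interior points are in~$\D_K$ and have the same stabilizer, so they lie in a single closed face of~$\D_K$. Hence the whole cell is in~$\D_K$. Therefore $\Delta(Y_K) = \Delta_K$, which also gives (T2).
\end{proof}

\section{Heights are rigid in rank at least two} \label{RigidSect}

From now on, $Y$ is an abstract thick part of rank $q \ge 2$, and we use the notation of Section~\ref{AptSect}. Roots are those of~$V$. Note that if $n$ is unipotent and fixes $\xi$, then
\begin{equation} \label{FixRule}
h_{gn\xi}(gno) = h_{g\xi}(go) .
\end{equation}

\begin{lem} \label{Glue}
There is a constant~$C$, such that the following hold for all $g \in G$.
\begin{enumerate}
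\item \label{Glue-prod} If $u_i \in U_{\alpha_i}$, where the roots $\alpha_1,\ldots,\alpha_m$ are pairwise linearly independent, then $\|g u_1 \cdots u_m\| \le C \sum_i \|gu_i\|$.
\item \label{Glue-factor} If $n = u_1 \cdots u_m \in N_\sigma$ is factored as in~\eqref{Factor}, then $\|gu_i\| \le C\bigl( \|g\| + \|gn\| \bigr)$ for each~$i$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{Glue-prod}) Suppose $m = 2$. By perturbing a point where $\alpha_1 > 0 = \alpha_2$, we find $\xi \in V$, such that $\alpha_2(\xi) < 0$, and every root $a\alpha_1 + b\alpha_2$ with $a > 0$ is positive on~$\xi$. Then $u_2^{-1}u_1u_2$ fixes~$\xi$, while $u_2$ fixes the half-space $\{\alpha_2 \ge 0\}$. Put $g' = gu_1u_2$. By~\eqref{FixRule},
$$ h_{g'\xi}(g'o) = h_{gu_2\xi}(gu_2o), \qquad h_{g'\zeta}(g'o) = h_{gu_1\zeta}(gu_1o) \quad \text{if $\alpha_2(\zeta) \ge 0$.} $$
The half-space and~$\xi$ generate~$V$ as a cone, so \eqref{SpanRule} applies. For $m > 2$, use induction, with $gu_1$ in place of~$g$, and then the case $m = 2$.

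(\ref{Glue-factor}) We prove this for $n = u_j \cdots u_m$, by downward induction on~$j$. Let $\xi$ be interior to the cell~$\sigma_j$ of the gallery. Then $\alpha_j(\xi) < 0$, and $u_{j+1} \cdots u_m$ fixes~$\xi$. Hence
$$ h_{gu_j\xi}(gu_jo) = h_{gn\xi}(gno), \qquad h_{gu_j\zeta}(gu_jo) = h_{g\zeta}(go) \quad \text{if $\alpha_j(\zeta) \ge 0$.} $$
This bounds $\|gu_j\|$. The induction hypothesis, for $gu_j$, then bounds $\|gu_ju_i\|$ for $i > j$. Finally, (\ref{Glue-prod}) gives $\|gu_i\| = \|(gu_j) u_j^{-1} u_i\| \le C\bigl( \|g\| + \|gu_ju_i\| \bigr)$.
\end{proof}

\begin{lem} \label{Fold}
Let $\alpha$ be a root, and let $t \ge 0$. There is a compact set $\omega_t \subseteq U_\alpha \smallsetminus \{1\}$, and a neighborhood $O_t$ of~$1$ in~$U_\alpha$, such that the following hold whenever $\|g\| \le t$.
\begin{enumerate}
\item \label{Fold-sum} If $1 \ne u \in U_\alpha$ and $\|gu\| < \infty$, then $g\xi + gu\xi = 2g\bar\xi$ for all $\xi \in V$ with $\alpha(\xi) \le 0$. Here $\bar\xi$ is the orthogonal projection of~$\xi$ to $\ker\alpha$.
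\item \label{Fold-discrete} If $u \in O_t$ and $\|gu\| \le t$, then $u = 1$.
\item \label{Fold-thick} There is $u \in \omega_t$ with $\|gu\|$ bounded in terms of~$t$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume $g = 1$, and put $\nu = -\alpha/|\alpha|$.

(\ref{Fold-sum}) Let $p$ be interior to a panel $\tau \subseteq \ker\alpha$. For small $\epsilon > 0$, the point $\eta = p + \epsilon\nu$ is interior to a cell $\sigma \supset \tau$. We have $u\eta \ne \eta$, because $u \in N_{-\eta}$. By Lemma~\ref{Generic}(\ref{Generic-in}), we may write $u\eta = n\zeta$, with $n \in N_\sigma$ and $\eta \ne \zeta \in V$. Both $u$ and~$n$ fix~$\tau$, so each point of~$\tau$ is equidistant from $\zeta$ and~$\eta$. Hence $\zeta = p - \epsilon\nu$, and $d(\eta,u\eta) = 2\epsilon$.

Since $u$ centralizes $\ker\alpha$, it preserves the parallel set of the flat $\exp(\ker\alpha)o$. The Tits cone of this parallel set is a metric product $\ker\alpha \times \cone'$ that contains~$V$, and $u$ acts only on the second factor. So $d(\nu,u\nu) = 2$. That is, $\nu$ and~$u\nu$ are antipodes in~$\cone'$, and the formula follows.

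(\ref{Fold-discrete}) If $u \ne 1$ and $\|u\| \le t$, then $h_\nu + h_{u\nu} \ge 0$, by~(\ref{Fold-sum}). At $z = \exp\bigl((t+1)\nu\bigr) o$, we have $h_\nu(z) \le -1$ and $h_{u\nu}(uz) \le -1$. So $d(z,uz) \ge 2$.

(\ref{Fold-thick}) Choose $\sigma$ and a gallery with $\alpha_1 = \alpha$. Let $\omega$ be as in Lemma~\ref{Frames}(\ref{Frames-dense}), and fix $n_0 \in U_\alpha$ outside the image of~$\omega$ under $N_\sigma \to U_\alpha$. There is $n \in n_0\omega^{-1}$ with $\|n\|$ bounded. Take $u$ to be its first factor, and apply Lemma~\ref{Glue}(\ref{Glue-factor}).
\end{proof}

By a \emph{gauge} we mean a nondecreasing function $\phi \colon [0,\infty] \to [0,\infty]$ that is finite on $[0,\infty)$. The next proposition says that a height which is controlled by~$h$ on one unipotent radical agrees with~$h$ on all of~$\D$, up to a bounded error.

\begin{prop} \label{Rigid}
Let
\begin{itemize}
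\item $h'$ be a height,
\item $0 \ne p \in V$, and
\item $\phi$ be a gauge, such that $\|n\|' \le \phi(\|n\|)$ for all $n \in N_p$.
\end{itemize}
Then $|h'_\xi - h_\xi| \le C|\xi|$ for all $\xi \in \D$, where the constant~$C$ depends on $p$, $\phi$ and an upper bound for~$\|1\|$.
\end{prop}

\begin{proof}
Increase $C_0$ so that $\|1\| \le C_0$. For $\xi \in \D$, the difference $h'_\xi - h_\xi$ is a constant (possibly $+\infty$). Since $h_{g\xi} + h_{g(-\xi)} \ge 0$, and likewise for~$h'$, we have
\begin{equation} \label{Compare}
|h'_{g\xi} - h_{g\xi}| \le \bigl( \|g\| + \|g\|' \bigr) |\xi| \qquad \text{if $\xi \in V$ and $\|g\| < \infty$.}
\end{equation}

Choose a finite set $\Pi \subset V \smallsetminus \{0\}$ that contains~$p$ and meets every panel. (This is possible because $q \ge 2$.) Each $G$-orbit in~$\cone$ meets~$V$ in a finite set, so we may assume $G\Pi \cap V = \Pi$. For a gauge~$\psi$, call a point $\theta \in \D \cap G\Pi$
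\begin{itemize}
\item \emph{$\psi$-good} if $\|g\|' \le \psi(\|g\|)$ for every $g \in G$ with $\theta \in gV$, and
\item \emph{weakly $\psi$-good} if $\theta = g_0p_0$ for some $p_0 \in \Pi$ and some~$g_0$ with $\|g_0\| \le C_0$, such that $\|g_0n\|' \le \psi(\|g_0n\|)$ for all $n \in N_{p_0}$.
\end{itemize}

\emph{Step 1. A weakly $\psi$-good point is $\psi'$-good, for a gauge $\psi'$ that depends only on~$\psi$.}
Let $\theta = g_0p_0$ be weakly $\psi$-good. By~\eqref{Compare}, $h'_\theta - h_\theta$ is bounded. We claim:
\begin{itemize}
\item[$(*)$] if $\theta'$ is an antipode of~$\theta$ with $\inf_X (h_\theta + h_{\theta'}) \le s$, then $h'_{\theta'} - h_{\theta'}$ is bounded in terms of $s$ and~$\psi$.
\end{itemize}
Write $\theta' = g_0n(-p_0)$, with $n \in N_{p_0}$. By Lemma~\ref{Busemann}(\ref{Busemann-min}), the infimum is attained at~$g_0no$, so $h_{\theta'}(g_0no) \le s + C_0|p_0|$. Also, $N_{p_0}$ fixes a neighborhood of~$p_0$ in~$V$. So \eqref{FixRule} and~\eqref{SpanRule} bound $\|g_0n\|$. Then $\|g_0n\|'$ is bounded too, and \eqref{Compare} proves~$(*)$.

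Now suppose $\|g\| \le t$ and $\theta = gp_1$, with $p_1 \in \Pi$. In this paragraph, ``bounded'' means bounded above in terms of $t$ and~$\psi$. For a root~$\alpha$ with $\alpha(p_1) > 0$, let $u \in U_\alpha$ be given by Lemma~\ref{Fold}(\ref{Fold-thick}). The points $g(-p_1)$ and $gu(-p_1)$ are antipodes of~$\theta$, and $h_\xi(go)$ is bounded when $\xi$ is any of these three points. By~$(*)$, the same is true of $h'_\xi(go)$. By Lemma~\ref{Fold}(\ref{Fold-sum}),
$$ \bigl( g(-p_1) + gu(-p_1) \bigr) + 2\theta = \frac{2\alpha(p_1)}{|\alpha|^2} \, g\alpha . $$
Since $h'$ is subadditive, $h'_{g\alpha}(go)$ is bounded. Hence $\|g\|'$ is bounded, by Lemma~\ref{PosSpan} and~\eqref{SpanRule}.

\emph{Step 2. If $\theta$ is $\psi$-good, and $\theta_1 \in G\Pi$ lies in a cell of~$\D$ together with~$\theta$, then $\theta_1$ is weakly $\psi$-good.}
By Lemma~\ref{Frames}(\ref{Frames-exist}), the cell is $g_0\sigma$ with $\|g_0\| \le C_0$. Write $\theta_1 = g_0p_0$. Every $n \in N_{p_0}$ fixes~$\sigma$, so $\theta \in g_0nV$. Therefore $\|g_0n\|' \le \psi(\|g_0n\|)$.

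\emph{Step 3.} By hypothesis, $p$ is weakly $\phi$-good. Given $\xi \in \D$, Corollary~\ref{Galleries} provides a gallery of bounded length from a cell containing~$p$ to a cell containing~$\xi$. Each of its panels meets~$G\Pi$. Applying Steps 1 and~2 a bounded number of times, we find a $\psi$-good point in the last cell, with $\psi$ independent of~$\xi$. This cell is $g\sigma$ for some~$g$ with $\|g\| \le C_0$. So $\|g\|' \le \psi(C_0)$, and \eqref{Compare} completes the proof.
\end{proof}

\begin{notation}
For $g \in G$, let $\ell(g)$ be the Hausdorff distance between $Y$ and~$gY$. Put
$$ E_t = \{\, g \in G \mid \ell(g) \le t \,\}, \qquad E = \bigcup_{t<\infty} E_t . $$
The function $\ell$ is symmetric and subadditive, so $E$ is a group. It preserves~$\D$, and $\|g\| \le \|1\| + \ell(g)$.
\end{notation}

\begin{cor} \label{Symmetries}
Let $\sigma$ be a cell of~$V$.
\begin{enumerate}
\item \label{Symmetries-bound} For each $t$ there is~$t'$, such that every $n \in N_\sigma$ with $\|n\| \le t$ is in~$E_{t'}$. In particular, $n \in E$ if and only if $nV \subseteq \D$.
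\item \label{Symmetries-Delone} For each~$t$, the set $E_t \cap N_\sigma$ meets every compact set in a finite set. For large~$t$, it is relatively dense in~$N_\sigma$.
\item \label{Symmetries-Zariski} $E \cap N_\sigma$ is Zariski dense in~$N_\sigma$, and $E$ is Zariski dense in~$G$ (both viewed as real groups).
\end{enumerate}
\end{cor}

\begin{proof}
(\ref{Symmetries-bound}) We may assume $t \ge \|1\|$. By Lemma~\ref{Glue}(\ref{Glue-factor}), it is enough to treat $n = u \in U_\alpha$. Let $h'$ be the height of $Y' = u^{-1}Y$, so that $\|g\|' = \|ug\|$. Choose $0 \ne p \in \ker\alpha$. An element $n'$ of~$N_p$ is a product of factors $u_i \in U_{\alpha_i}$ with $\alpha_i(p) > 0$, and none of these roots is proportional to~$\alpha$. So the two parts of Lemma~\ref{Glue} give
$$ \|n'\|' = \|un'\| \le C\bigl( \|u\| + \|1\| + \|n'\| \bigr) . $$
By Proposition~\ref{Rigid} and~\eqref{Dist}, we have $d(x,Y) \le d(x,Y') + t'$ for all~$x$, where $t'$ depends only on~$t$. Since $\|1\|' = \|u\|$ and $\|u^{-1}\|' = \|1\|$, the same argument applies to $Y'$ and~$u^{-1}$, and gives the opposite inequality.

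(\ref{Symmetries-Delone}) Relative density follows from (\ref{Symmetries-bound}) and Lemma~\ref{Frames}(\ref{Frames-dense}). Since $E_t^{-1}E_t \subseteq E_{2t}$, Lemma~\ref{Fold}(\ref{Fold-discrete}) shows that every set $E_t \cap U_\alpha$ is uniformly discrete. The factors of elements of $E_t \cap N_\sigma$ lie in such sets, by Lemma~\ref{Glue}(\ref{Glue-factor}) and~(\ref{Symmetries-bound}).

(\ref{Symmetries-Zariski}) A relatively dense subgroup of a unipotent group is Zariski dense, and $N_\sigma$ and $N_{-\sigma}$ generate~$G$.
\end{proof}

\section{Abstract thick parts of rank at least two are arithmetic} \label{ArithSect}

\begin{notation}
Fix a cell~$\sigma$ of~$V$, and let $\fn_\sigma$ be the Lie algebra of~$N_\sigma$. Let:
\begin{itemize}
\item $\fz$ be the last nonzero term of the lower central series of~$\fn_\sigma$,
\item $\A_0 \subseteq \End_k \fz$ be the $\Q$-span of the restrictions of the elements of $E \cap P_\sigma$, and
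\item $\A \subseteq \End_k \fg$ be the $\Q$-span of~$E$.
\end{itemize}
A nonzero weight space of~$\fz$ is $P_\sigma$-invariant, so it generates the simple Lie algebra~$\fg$ as a module over~$\fn_{-\sigma}$. Hence $\fz = \fg_\beta$, where $\beta$ is the unique root that is largest on the interior of~$\sigma$. As $\sigma$ varies, $\beta$ runs through the vertices of the convex hull of the roots. So these roots span~$V$.
\end{notation}

The following lemma uses ideas from the theory of quasicrystals \cite{Meyer,Lagarias}.

\begin{lem} \label{MeyerLem}
The algebra $\A_0$ is finite-dimensional over~$\Q$.
\end{lem}

\begin{proof}
Put $S_t = \{\, e \in \fz \mid \exp e \in E_t \,\}$. These sets are locally finite, and $S_t - S_t \subseteq S_{2t}$.

They are also relatively dense for large~$t$. Indeed, iterated commutators of maximal length induce a multilinear map from $\fn_\sigma/[\fn_\sigma,\fn_\sigma]$ to~$\fz$, whose image spans~$\fz$. The image~$\bar S$ of some $E_s \cap N_\sigma$ in this quotient is relatively dense. By fixing all arguments but one in a basis taken from~$\bar S$, we get finitely many linear maps~$T_j$ whose images span~$\fz$. Then $\sum_j T_j(\bar S)$ is relatively dense, and lies in some~$S_t$.

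Call a finite-dimensional $\Q$-subspace $W$ of~$\fz$ \emph{large} if some $W \cap S_t$ is relatively dense in~$\fz$. Large subspaces exist. For, if $S_t$ is relatively dense, then each of its points is joined to~$0$ by a chain in~$S_t$ with bounded steps, and these steps lie in a finite subset of~$S_{2t}$.

Suppose $W \cap S_t$ and $W' \cap S_t$ are both relatively dense. For each $w \in W \cap S_t$, choose $w' \in W' \cap S_t$ at bounded distance. There are only finitely many differences $w - w'$. Choose one pair $(w_0,w_0')$ for each. Then $w - w_0 = w' - w_0'$ lies in $W \cap W' \cap S_{2t}$, and is at bounded distance from~$w$. So $W \cap W'$ is large.

Hence there is a smallest large subspace~$W$. For $g \in E \cap P_\sigma$, we have $gS_t \subseteq S_{t+2\ell(g)}$, so $gW$ is large, and therefore $gW = W$. Since $W$ spans~$\fz$ over~$\R$, the algebra $\A_0$ embeds in $\End_\Q W$.
\end{proof}

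The last paragraph of the next proof is in the spirit of \cite{Vinberg}.

\begin{prop} \label{Field}
There is a number field form $(K,\fg_K)$ of~$\fg$, such that $E \subseteq \GG(K)$, and $\A_0$ contains the scalars~$K$. It does not depend on~$\sigma$.
\end{prop}

\begin{proof}
For $T \in \End_k\fg$, let $c(T) \in \End_k\fz$ be the restriction of~$T$ to~$\fz$, followed by the projection to the weight space~$\fz$. We claim that $c(E) \subseteq \A_0$.

Suppose first that $g \in E$ lies in the open dense set $N_{-\sigma}P_\sigma$, and write $g = ng'$ accordingly. Then $\D$ contains $n\sigma = g\sigma$ and $n(-\sigma) = -\sigma$, so it contains~$nV$. By Corollary~\ref{Symmetries}(\ref{Symmetries-bound}), we have $n \in E$. So $g' \in E \cap P_\sigma$, and $c(g) = g'|_{\fz}$ is in~$\A_0$.

Now let $g \in E$ be arbitrary. The set $N_{-\sigma}P_\sigma$ is Zariski open in~$G$, and it meets $gN_{-\sigma}$. By Corollary~\ref{Symmetries}(\ref{Symmetries-Zariski}), it contains $gu$ for some $u \in E \cap N_{-\sigma}$. Since $gu^j$ is a polynomial in~$j$, it contains $gu^j$ for all but finitely many integers~$j$. By polynomial interpolation, $c(g)$ is a rational combination of the corresponding values $c(gu^j)$. This proves the claim.

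Since $E$ acts irreducibly on~$\fg$, there are finitely many $a_i,b_i \in E$ for which the linear map $T \mapsto \bigl( c(a_iTb_i) \bigr)_i$ is injective on $\End_k\fg$. It takes $\A$ into a power of~$\A_0$. So $\A$ is finite-dimensional over~$\Q$, by Lemma~\ref{MeyerLem}.

The Lie algebra $\fg$ is absolutely simple over~$k$, so Burnside's theorem gives $k\A = \End_k\fg$. Therefore $\A$ has no nonzero nilpotent ideal, and its center~$K$ is a subfield of~$k$. So $\A$ is central simple over the number field~$K$, and $\A \otimes_K k = \End_k\fg$. Thus $\A$ is a $K$-structure on $\End_k\fg$, for which $E$ consists of $K$-points. Hence the Zariski closure of~$E$ is defined over~$K$, and so is its Lie algebra. This says that $\fg_K = \{\, e \in \fg \mid \ad e \in \A \,\}$ is a $K$-form of~$\fg$. It is preserved by~$E$. If $k = \mathbb{C}$, then $K \not\subset \R$, because $E$ is Zariski dense in the real group~$G$. Finally, $K = c(K) \subseteq \A_0$.
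\end{proof}

\begin{lem} \label{Torus}
The coroot $\beta^\vee = 2\beta/|\beta|^2$ is the derivative of a $K$-cocharacter $\lambda \mapsto \lambda^{\beta^\vee}$ of~$\GG$, and $\lambda^{\beta^\vee} \in E$ for all $\lambda \in K^\times$.
\end{lem}

\begin{proof}
Let $M_\pm = \{\, e \in \fg_{\pm\beta} \mid \exp e \in E \,\}$. These are nonzero subgroups of~$\fg_K$. Let $0 \ne e \in M_+$. By the Jacobson--Morozov theorem, in its graded form, there is an $\mathfrak{sl}_2$-triple $(e,H,f)$, such that $f \in \fg_{-\beta}$, and $H$ centralizes~$V$. Then $H' = \beta^\vee - H$ is diagonalizable with real eigenvalues, and commutes with the triple. We have
$$ \exp e = (\exp f) \, w \, (\exp f) , $$
where $w$ sends $H$ to~$-H$, and fixes the centralizer of the triple. So $(\exp e)\xi = (\exp f) w \xi$ for all $\xi \in V$ with $\beta(\xi) \le 0$, because $\exp f$ fixes these points of~$\cone$.

Take $\xi = -\beta^\vee = -H - H'$. Then
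$$ \xi + (\exp e)\xi = (\exp f)(\xi + w\xi) = (\exp f)(-2H') . $$
This is~$0$, by Lemma~\ref{Fold}(\ref{Fold-sum}). Hence $H = \beta^\vee$, and $w$ acts on~$V$ as the reflection in $\ker\beta$. It follows that $(\exp f)V \subseteq V \cup (\exp e)V \subseteq \D$. So $f \in M_-$, by Corollary~\ref{Symmetries}(\ref{Symmetries-bound}).

For a positive integer~$m$, apply the same argument to $mf \in M_-$ and the triple $(mf,-H,e/m)$. It gives $e/m \in M_+$. So $M_+$ is a $\Q$-vector space. It is invariant under $E \cap P_\sigma$, hence under $\A_0 \supseteq K$. Likewise, $M_-$ is a $K$-vector space. Thus $E$ contains $\exp(Ke)$ and $\exp(Kf)$. So it contains the image of $\SL_2(K)$ under the $K$-homomorphism $\SL_2 \to \GG$ given by the triple.
\end{proof}

These coroots span~$V$. So $V$ is the real span of the cocharacters of a $K$-split torus~$\mathbf{S}$. In particular, $V \subseteq \D_K$, and $N_\sigma$ is defined over~$K$. Choose an integer combination~$\chi$ of these coroots that is interior to~$\sigma$. Then $\lambda^\chi \in E$ for all $\lambda \in K^\times$, and the weights of~$\chi$ on~$\fn_\sigma$ are positive integers.

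\begin{lem} \label{AllRational}
The torus $\mathbf{S}$ is a maximal $K$-split torus, and $\D_K \subseteq \D$.
\end{lem}

\begin{proof}
We first show that $N_\sigma(K) \subseteq E$. Let $m$ be the largest weight of~$\chi$ on~$\fn_\sigma$. The $m$th finite difference of the polynomial $\lambda \mapsto \lambda^\chi|_{\fn_\sigma}$, with increments $\lambda_1,\ldots,\lambda_m \in K$, is $m!\,\lambda_1 \cdots \lambda_m$ times the projection to the top weight space. By downward induction on the weights, the additive group generated by the operators $\lambda^\chi|_{\fn_\sigma}$ contains the scalars~$K$.

Hence, in each quotient of the lower central series of~$N_\sigma$, the elements of~$E$ give a $K$-subspace of the $K$-points. This subspace spans the quotient over~$\R$, by Corollary~\ref{Symmetries}(\ref{Symmetries-Zariski}), so it consists of all the $K$-points. Therefore $N_\sigma(K) \subseteq E$. This holds for every cell~$\sigma$.

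Suppose $\mathbf{S}$ is contained in a larger $K$-split torus. The real span of its cocharacters contains some $A \ne 0$ that is orthogonal to~$V$. The elements $a_s = \exp(sA)$ fix each $\xi \in V$ and preserve its Busemann functions, so $\|ga_s\| = \|g\|$ for all~$g$. The spaces $\fg_\alpha$ generate~$\fg$, so one of them contains an eigenvector $e \in \fg_K$ of $\ad A$ with nonzero eigenvalue. Put $u_s = a_s^{-1} (\exp e) a_s \in U_\alpha$. Then $\|a_s\| = \|1\|$ and $\|a_su_s\| = \|\exp e\| < \infty$ for all~$s$, but $u_s \to 1$ as $s$ tends to one of $\pm\infty$. This contradicts Lemma~\ref{Fold}(\ref{Fold-discrete}).

So $\mathbf{S}$ is maximal. Now the Bruhat decomposition gives $\D_K = N_\sigma(K) \, V \subseteq \D$.
\end{proof}

The last ingredient is an expansion in powers of a Pisot number.

\begin{lem} \label{Pisot}
For each~$t$, the set $E_t \cap N_\sigma$ is bounded off~$v_0$.
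\end{lem}

\begin{proof}
By Minkowski's theorem, there is $\lambda \in \mathcal{O}_K$ whose absolute value is greater than~$1$ at~$v_0$, and less than~$1$ at the other archimedean places. Put $a = \lambda^\chi \in E$. We may assume $N_\sigma = (E_t \cap N_\sigma) \, \omega$, with $\omega$ compact. Given $n_0 \in E_t \cap N_\sigma$, choose $n_j \in E_t \cap N_\sigma$ and $w_j \in \omega$ inductively, so that
$$ a^{-1} n_{j-1} a = n_j w_j . $$
Then $\ell(w_j) \le 2t + 2\ell(a)$. Since conjugation by~$a^{-1}$ contracts~$N_\sigma$ at an exponential rate, the sequence~$n_j$ enters a compact set that does not depend on~$n_0$. By Corollary~\ref{Symmetries}(\ref{Symmetries-Delone}), there is therefore a finite set $\Phi \subset N_\sigma(K)$, independent of~$n_0$, that contains every~$w_i$ and some~$n_j$. For this~$j$,
$$ n_0 = (a^jn_ja^{-j}) (a^jw_ja^{-j}) \cdots (aw_1a^{-1}) . $$

At any other archimedean place, $a^i\Phi a^{-i}$ tends to~$1$ at an exponential rate. So these products are bounded there.

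To bound denominators, choose an $\mathcal{O}_K$-lattice $L_m$ in the $\chi$-weight space of weight~$m$ in~$\fg_K$. If the positive integer~$D$ is sufficiently divisible, then $\Phi$ preserves $\bigoplus_m D^{-m}L_m$. Conjugation by~$a$ multiplies the matrix blocks of elements of~$N_\sigma$ by nonnegative powers of~$\lambda$. So all of the factors preserve this lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}(\ref{MainThm-two})]
By Lemma~\ref{AllRational}, the form given by Proposition~\ref{Field} has $K$-rank~$q$. Let $h' = h^K$ be its height, from Section~\ref{ExistSect}. We have $\|1\|' < \infty$, since $V \subseteq \D_K$. By Corollary~\ref{Symmetries}(\ref{Symmetries-bound}), Lemma~\ref{Pisot} and Lemma~\ref{KHeight}(\ref{KHeight-invt}), there is a gauge~$\phi$ with $\|n\|' \le \phi(\|n\|)$ for all $n \in N_\sigma$. So Proposition~\ref{Rigid} gives
$$ |h^K_\xi - h_\xi| \le C|\xi| \qquad \text{for all $\xi \in \D$.} $$
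In particular, $\D \subseteq \D_K$. With Lemma~\ref{AllRational}, this shows that $\Delta(Y) = \Delta_K$. Now \eqref{Dist} and~\eqref{DistK} give $|d(x,Y) - d(x,Y_K)| \le C$ for all $x \in X$. So $Y$ is at finite Hausdorff distance from~$Y_K$, and hence from the orbits of~$\Lambda_K$, by Theorem~\ref{ExistThm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Classify}]
In view of the two theorems, it remains to see that $\Delta_K$ determines the form. The maximal linear subspaces~$V$ of~$\D_K$ are determined by~$\Delta_K$. For a cell~$\sigma$ of one of them, we have
$$ N_{\pm\sigma}(K) = \{\, n \in N_{\pm\sigma} \mid nV \subseteq \D_K \,\} . $$
The logarithms of these elements generate $\fg_K$ as a Lie ring, and $K$ is the set of scalars that preserve~$\fg_K$. This gives the bijection, and the first consequence. For the second, note that there are only countably many number fields in~$k$, and countably many isomorphism classes of finite-dimensional Lie algebras over each. An isomorphism between two $K$-forms extends to an automorphism of~$\fg$, which induces an isometry of~$X$.
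\end{proof}

\end{document}
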